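\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\bz}{\mathbb Z}
\newcommand{\bq}{\mathbb Q}
\newcommand{\bc}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\tT}{\tilde T}
\newcommand{\tB}{\tilde B}
\newcommand{\tP}{\tilde P}
\newcommand{\lam}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\eqm}{\operatorname{em}}

\title{The smooth locus of a Schubert variety\\ in an affine Grassmannian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}

Let $G$ be a simple complex algebraic group of adjoint type, with root
system $\Phi$, Weyl group $W$ and coweight lattice $P^\vee$. Its affine
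Grassmannian $\cL$ is paved by the Iwahori orbits $e_\lam$,
$\lam\in P^\vee$, whose closures $X_\lam$ are the affine Schubert
varieties. The components of $\cL$ are all isomorphic, and the one
indexed by the coroot lattice $Q^\vee$ is the space studied by Billey
and Mitchell \cite{BM}. They proved that a smooth $X_\lam$, or even one
satisfying integral Poincar\'e duality, is a closed orbit of a parabolic
subgroup. They also listed the rationally smooth $X_\lam$. Here we solve
the local smoothness problem: we determine the smooth locus of every
$X_\lam$, in all types.

The answer is given by a finite graph that does not depend on $\lam$.
For $w\in W$ and $\gamma\in\Phi^+$, put $c(w,\gamma)=0$ if $w\gamma>0$
and $c(w,\gamma)=\gamma^\vee$ if $w\gamma<0$. The \emph{quantum Bruhat
graph} \cite{BFP} has an edge $w\to ws_\gamma$, of weight $c(w,\gamma)$,
whenever
\[
\ell(ws_\gamma)=\ell(w)+1-2\rho(c(w,\gamma)).
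\]
Let $\ell(v,u)$ be the length of a shortest directed path from $v$ to
$u$. All such paths have the same total weight $\wt(v,u)$
\cite[Lemma 1]{Po}. Define
\[
D(v,u)=\{\gamma\in\Phi^+:\ \wt(v,u)=c(v,\gamma)+\wt(vs_\gamma,u)\}.
\]
We call $(v,u)$ a \emph{smooth pair} if there is a shortest path
$v=v_0\to\cdots\to v_k=u$, with $v_i=v_{i-1}s_{\gamma_i}$, such that
\begin{equation}\label{e:pair}
D(v_{i-1},u)-\{\gamma_i\}\equiv D(v_i,u)\pmod{\gamma_i}
\qquad(1\le i\le k).
\end{equation}
The congruence means that some bijection between the two sets changes
each root by a multiple of $\gamma_i$. We will see that the choice of
shortest path does not matter.

The \emph{chamber} of $\lam$ is the longest $u\in W$ such that
$\lam^+=u^{-1}\lam$ is dominant. For $v\in W$ set
\[
\lam_v=v\bigl(\lam^+-\wt(v,u)\bigr).
\]
We identify a coweight $\mu$ with the torus fixed point of $e_\mu$.

\begin{theorem}\label{smooth}
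Let $\lam$ be any coweight, $u$ its chamber, and $d=\dim X_\lam$. For a
fixed point $\mu\in X_\lam$ the following are equivalent:
\begin{enumerate}
\item[a)] $X_\lam$ is smooth at $\mu$;
\item[b)] $H_*(X_\lam,X_\lam-\{\mu\};\bz)\cong H_*(\bc^d,\bc^d-\{0\};\bz)$;
\item[c)] $\mu=\lam_v$ for a smooth pair $(v,u)$.
\end{enumerate}
Thus the smooth locus of $X_\lam$ is the union of the cells $e_{\lam_v}$
with $(v,u)$ a smooth pair.
\end{theorem}

No regularity is assumed of $\lam$. One table indexed by $W\times W$
therefore gives the smooth loci of all the infinitely many $X_\lam$. The
table contains the classical problem: for regular $\lam$, an open subset
of $X_\lam$ is an affine bundle over $\overline{BuB}/B$. The theorem
extends to the twisted affine Grassmannians, after the roots in
\eqref{e:pair} are rescaled (Theorem~\ref{twisted}).

The \emph{moment polytope} of $X_\lam$ is the convex hull of its fixed
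points. Its vertices turn out to be the $\lam_v$. Hence:

\begin{corollary}\label{vertexcor}
Every smooth fixed point of $X_\lam$ is a vertex of the moment polytope.
In particular the smooth locus has at most $|W|$ cells.
\end{corollary}

For anti-dominant $\lam$ the vertices form a single $W$-orbit, and the
corollary is the theorem of Evens and Mirkovi\'c (\cite{EM}; see also
\cite{MOV}). In Section~\ref{s:orbits} we use the corollary to recover
the smoothness theorem of \cite{BM} without any division into types.

Billey and Mitchell conjectured, in the introduction to the arXiv
version of \cite{BM}, that the smooth locus of $X_\lam$ is always a
single orbit of the stabilizer of $X_\lam$. This is false in every type
of rank at least two. Away from the walls it holds only for translates
of the varieties treated by Evens and Mirkovi\'c.

\begin{corollary}\label{conj}
Suppose $|\alpha(\lam)|\ge2$ for all roots $\alpha$. The smooth locus of
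$X_\lam$ is one orbit of its stabilizer if and only if $z^pX_\lam$ is
$G(\bc[z])$-stable for some $p$ that is zero or a minuscule fundamental
coweight. This happens in exactly $|P^\vee/Q^\vee|$ of the $|W|$
chambers.
\end{corollary}

In the simply-laced case \eqref{e:pair} reduces to counting.

\begin{corollary}\label{ade}
In types $ADE$, the pair $(v,u)$ is smooth if and only if
$|D(w,u)|=\ell(w,u)$ for all $w$ on one shortest path from $v$ to $u$. A
fixed point of $X_\lam$ is smooth if and only if it is rationally smooth
and is a vertex of the moment polytope.
\end{corollary}

The same graph governs rational smoothness. Call $(v,u)$ a
\emph{rationally smooth pair} if $|D(w,u)|=\ell(w,u)$ for all $w$ on all
shortest paths from $v$ to $u$. The coweights with chamber $u$ are
exactly
\begin{equation}\label{e:restricted}
\lam=\xi+u\nu,\qquad\text{where $\nu$ is dominant and}\quad
\xi=\xi(u)=u\sum_{i:\,u\alpha_i>0}\omega_i^\vee .
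\end{equation}

\begin{theorem}\label{rational}
Suppose that $\nu$ is strictly dominant, as it is if
$|\alpha(\lam)|\ge2$ for all roots. Then the rationally smooth fixed
points of $X_\lam$ are the coweights
\[
\lam_v-\sum_{j\in J}c_j\,v\alpha_j^\vee,\qquad
c_j\in\bz,\quad 0\le c_j\le\alpha_j(\nu),
\]
where $(v,u)$ is a rationally smooth pair and $J$ is a set of pairwise
non-adjacent nodes of the Dynkin diagram such that $\xi_{vs_j}=\xi_v$
for all $j\in J$.
\end{theorem}

When $\nu$ lies on a wall we do not obtain a closed list of the
rationally smooth points. In that case Proposition~\ref{steinberg}
reduces the question to the $|W|$ varieties $X_{\xi(u)}$.

\medskip

Smooth loci were known before in special cases. For anti-dominant $\lam$
the twisted form of the Evens--Mirkovi\'c theorem was conjectured by
Haines and Richarz \cite{HR}. It was proved by Besson and Hong
\cite{BH2} in most types and by Pappas and Zhou \cite{PZ} in general.
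Kuttler and Lakshmibai \cite{KL} treated two families in type $A$. Boe
and Graham \cite{BG}, completing work of Graham and Li, treated the
affine flag variety of type $\tilde A_2$. Any single point can also be
tested by Kumar's criterion \cite[Chapter 12]{Ku}, through a computation
that grows with $\lam$. Juteau and Williamson \cite{JW} proved
(b) $\Rightarrow$ (a) when (b) is assumed on a whole neighborhood
of~$\mu$.

On the combinatorial side, the link between affine Bruhat order and the
quantum Bruhat graph is due to Lam and Shimozono \cite{LS}, and
Schremmer \cite{Sc} freed it from regularity assumptions. Besson and
Hong \cite{BH1} gave an algorithm for the vertices of the moment
polytope. He and Yu \cite{HY} have attached to each pair $(v,u)$ an
affine Richardson variety that is independent of choices; compare
Theorem~\ref{vertices}(b).

\medskip

\noindent{\it Outline of the proofs:} A fixed point that is not a vertex
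has a tangent vector of imaginary weight, and so is singular. Such
vectors are also the source of singularities in \cite{KL} and \cite{PZ}.
Next we convolve $X_\lam$ with an anti-dominant Schubert variety. This
moves $\lam$ far from the walls without changing the singularities at
the vertices, and the Bruhat order near the top is then given by the
quantum Bruhat graph. Finally we descend from $\lam$ one covering at a
time, comparing tangent spaces at the two ends of an invariant curve.
That comparison is an idea of Peterson, developed by Carrell and Kuttler
\cite{CK}; a related analysis is due to Dyer \cite{Dy}.

\section{Notation}\label{s:notation}

\noindent
$T\subset B$: maximal torus and Borel subgroup of $G$

\noindent
$\alpha_i$, $s_i$, $\omega_i^\vee$: simple roots, simple reflections,
fundamental coweights

\noindent
$N=|\Phi^+|$; \ $2\rho$: sum of the positive roots; \ $w_0$: longest
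element of $W$

\noindent
$Q$: root lattice; \ $Q^\vee_+$: sums of positive coroots, including $0$

\noindent
$\mathfrak t=P^\vee\otimes\mathbb R$, with a $W$-invariant inner product
$(\ ,\ )$

\noindent
$\eps$: a point of the fundamental alcove, so $0<\alpha(\eps)<1$ for
$\alpha\in\Phi^+$

\noindent
$\tP=G(\bc[z])$; \ $\tB=\{f\in\tP:f(0)\in B\}$; \
$\cL=G(\bc[z,z^{-1}])/\tP$

\noindent
$\tT=T\times\bc^\times$, the second factor rotating loops

\noindent
$\ell(\lam)=\dim X_\lam$; \ $\Psi_\lam=\{\mu:\mu\le\lam\}$, the set of
$T$-fixed points of $X_\lam$

\medskip

The coweight $\mu$ stands for the point $z^{-\mu}\tP$, and
$e_\mu=\tB\mu$. This gives the same indexing of cells as in \cite{BM}.
When $\lam$ is fixed we write $X=X_\lam$ and $\Psi=\Psi_\lam$. The facts
below are standard; see \cite[Chapters 7, 8, 12, 13]{Ku}.

\medskip

\noindent{\it Affine roots.} We view characters of $\tT$ as affine
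functions on $\mathfrak t$, and restriction to $T$ takes the linear
part. The real roots are $a=\alpha+k$ with $\alpha\in\Phi$, $k\in\bz$.
They are primitive characters. The imaginary roots are the nonzero
integer constants. The root subgroup $U_a$ lies in $\tB$ when
$a(\eps)>0$, and it fixes $\mu$ when $a(\mu)\ge0$. The tangent space
$T_\mu\cL$ is the quotient of the loop algebra by the stabilizer of
$\mu$, and is the sum of the root spaces with $a(\mu)<0$.

\medskip

\noindent{\it Length and order.} If $\mu$ has chamber $v$, then
$v\Phi^+=\{\alpha:\alpha(\mu-\eps)>0\}$. Counting the roots with
$a(\mu)<0<a(\eps)$ gives
\begin{equation}\label{e:length}
\ell(\mu)=2\rho(\mu^+)+\ell(v)-N.
\end{equation}
Each line $\mu+\bz\alpha^\vee$ is totally ordered, by the rule
\begin{equation}\label{e:order}
\eta<\eta'\iff|\alpha(\eta-\eps)|<|\alpha(\eta'-\eps)|.
\end{equation}
Thus $\Psi$ meets such a line in an unbroken string. These relations
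generate the Bruhat order, which is graded by $\ell$. If $\mu\le\lam$
then $\lam^+-\mu^+\in Q_+^\vee$.

\medskip

\noindent{\it Invariant curves.} The irreducible $\tT$-invariant curves
through $\mu$ are indexed by the real roots $a=\alpha+k$ with
$a(\mu)<0$. The curve $C_a\cong\mathbb P^1$ has tangent weight $a$ at
$\mu$, and its other fixed point is $\mu-a(\mu)\alpha^\vee$. It lies in
$X$ exactly when both fixed points do. We write $E(\mu)$ for the set of
$a$ with $C_a\subset X$. No two elements of $E(\mu)$ are proportional.

\medskip

\noindent{\it Charts and slices.} The variety $X$ is normal. Each
$\mu\in\Psi$ has a $\tT$-stable affine open neighborhood $A_\mu$, which
some one-parameter subgroup of $\tT$ contracts to $\mu$. There is an
equivariant isomorphism $A_\mu\cong e_\mu\times Z_\mu$, compatible with
the decomposition into cells. The \emph{slice} $Z_\mu$ is irreducible of
dimension $\ell(\lam)-\ell(\mu)$. Its invariant curves are those leading
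from $\mu$ to larger elements of $\Psi$. By the Carrell--Peterson
criterion, $X$ is rationally smooth at $\mu$ if and only if $Z_\eta$ has
exactly $\dim Z_\eta$ invariant curves for all $\mu\le\eta\le\lam$.

\medskip

\noindent{\it The projective embedding.} Put
$\Lambda_\mu=(\mu,\cdot)-\frac12(\mu,\mu)$. With the inner product
suitably scaled, $X$ has an equivariant projective embedding in which
the weights of the lines $\eta$ and $\mu$ differ by
$\Lambda_\eta-\Lambda_\mu$.

\section{The moment polytope}\label{s:polytope}

We begin with a well-known projection (compare \cite{Br}, \cite{CK}).
Let $A$ be $A_\mu$ or $Z_\mu$. Each invariant curve of $A$ is a copy of
the representation $\bc_a$ for some $a$. Extend its coordinate to an
eigenfunction $f_a$ on $A$, and set
\[
\pi=(f_a):A\longrightarrow\bigoplus_a\bc_a .
\]

\begin{lemma}\label{finite}
The map $\pi$ is finite, and the preimage of the axis $\bc_a$ is
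$C_a\cap A$.
\end{lemma}

\begin{proof}
A closed invariant subset of $A$ of positive dimension contains an
invariant curve, by Borel's fixed point theorem applied to its
projectivization. Hence $\pi^{-1}(0)=\{\mu\}$. Since $\bc[A]$ is
positively graded, $\pi$ is finite. The preimage of an axis is therefore
a union of invariant curves, and $f_b$ is nonzero on $C_b$.
\end{proof}

\begin{lemma}\label{cone}
Let $\mu\in\Psi$ and $w\in W$, and suppose that
$\mu+w\gamma^\vee\notin\Psi$ for all $\gamma\in\Phi^+$. Then $T_\mu X$
has no imaginary weight, and $\Psi\subset\mu-wQ_+^\vee$.
\end{lemma}

\begin{proof}
Because strings are unbroken, every $a\in E(\mu)$ has linear part in
$-w\Phi^+$. Let $f\ne0$ be an eigenfunction on $A_\mu$, of weight
$-\chi$. It satisfies a homogeneous integral equation over the ring
generated by the $f_a$. As $A_\mu$ is irreducible, we may take the
constant term to be nonzero. Hence $\chi$ is a nonnegative rational
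combination of $E(\mu)$.

This applies to each weight $\chi$ of $T_\mu X$. Since $\chi\ne0$, its
linear part is nonzero, which is the first claim. For $\eta\in\Psi$
choose a homogeneous coordinate $q_\eta$ that is an eigenvector and is
nonzero at $\eta$. The zero set of $q_\mu$ is closed, invariant and
misses $\mu$, so it misses $A_\mu$. Taking $f=q_\eta/q_\mu$ gives
$\chi=\Lambda_\eta-\Lambda_\mu$, with linear part $(\eta-\mu,\cdot)$.
Since $\eta-\mu\in Q^\vee$, the second claim follows.
\end{proof}

\begin{proposition}\label{vertex}
Let $\mu\in\Psi$ have chamber $v$. The following are equivalent:
\begin{enumerate}
\item[a)] $T_\mu X$ has no imaginary weight;
\item[b)] $\mu+v\gamma^\vee\notin\Psi$ for all $\gamma\in\Phi^+$;
\item[c)] $\Psi\subset\mu-vQ_+^\vee$;
\item[d)] $\mu$ is a vertex of the moment polytope.
\end{enumerate}
These conditions hold if $X$ is smooth at $\mu$.
\end{proposition}

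\begin{proof}
By Lemma~\ref{cone}, (b) implies (a) and (c). Clearly (c) implies (d).
Now suppose (b) fails, so $\mu+\alpha^\vee\in\Psi$ for a root $\alpha$
with $\alpha(\mu-\eps)>0$. By \eqref{e:order} we have
$\mu-\alpha^\vee<\mu+\alpha^\vee$. So $\mu$ is the midpoint of two
points of $\Psi$, and (d) fails. Consider the affine roots
\begin{equation}\label{e:ab}
a=\alpha-\alpha(\mu)-1,\qquad b=\alpha(\mu)-\alpha .
\end{equation}
Then $a\in E(\mu)$, so the root vector $x_a$ lies in $T_\mu X$. Since
$b(\eps)>0=b(\mu)$, the group $U_b$ preserves $X$ and fixes $\mu$. Hence
$T_\mu X$ contains $[x_b,x_a]$, a nonzero multiple of
$z^{-1}\alpha^\vee$. So (a) fails too.

If $X$ is smooth at $\mu$, then $X^T$ is smooth there, with tangent
space $(T_\mu X)^T$. As $X^T$ is finite, (a) holds.
\end{proof}

\section{The quantum Bruhat graph and the coweight lattice}\label{s:qbg}

\subsection{Deep coweights}

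The description of coverings in the next lemma is due to Lam and
Shimozono \cite{LS}. We include the proof in our conventions.

\begin{lemma}\label{successor}
Let $\mu$ have chamber $v$, and let $\gamma\in\Phi^+$. On the line
$\mu+\bz v\gamma^\vee$, the two elements following $\mu$ are
\[
\mu^\gamma=vs_\gamma\bigl(\mu^++c(v,\gamma)\bigr)
\qquad\text{and}\qquad \mu+v\gamma^\vee,
\]
in that order. Suppose also that $\alpha_i(\mu^+)\ge4$ for all $i$. Then
these elements have chambers $vs_\gamma$ and $v$, and the elements
covering $\mu$ are the $\mu^\gamma$ for which $v\to vs_\gamma$ is an
edge.
\end{lemma}

\begin{proof}
Put $\alpha=v\gamma$ and $t=\alpha(\mu-\eps)$, a positive non-integer.
On the line, $\alpha(\,\cdot-\eps)$ takes the values $t+2\bz$. Exactly
one of these has absolute value strictly between $t$ and $t+2$. Let
$\chi=0$ if $\alpha>0$ and $\chi=1$ otherwise. Then
$\mu^\gamma=\mu-(\alpha(\mu)+\chi)\alpha^\vee$, and
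\[
\alpha(\mu^\gamma-\eps)=-t-2(\alpha(\eps)+\chi),
\qquad 0<\alpha(\eps)+\chi<1.
\]
This proves the first assertion. Under the extra hypothesis
$\mu^++\gamma^\vee$ is strictly dominant, which identifies the chambers.
An element covering $\mu$ must be its successor on some line. By
\eqref{e:length}, $\ell(\mu^\gamma)=\ell(\mu)+1$ exactly when
$v\to vs_\gamma$ is an edge.
\end{proof}

Call $\lam$ \emph{deep} if $\alpha_i(\lam^+)\ge2N+4$ for all $i$.

\begin{proposition}\label{deep}
Let $\lam$ be deep with chamber $u$, and let $v\in W$.
\begin{enumerate}
\item[a)] $\lam_v\in\Psi\subset\lam_v-vQ_+^\vee$, and
$\ell(\lam)-\ell(\lam_v)=\ell(v,u)$.
\item[b)] The saturated chains from $\lam_v$ to $\lam$ are the sequences
$\lam_{v_0}<\cdots<\lam_{v_k}$, where $v_0\to\cdots\to v_k$ is a
shortest path from $v$ to $u$.
\item[c)] The invariant curves of $Z_{\lam_v}$ are indexed by
$\gamma\in D(v,u)$. The curve indexed by $\gamma$ leads to
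$\lam_{vs_\gamma}$ and has $T$-weight $-v\gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $\mu\in\Psi$ has codimension at most $N$, then
$\rho(\lam^+-\mu^+)\le N$ by \eqref{e:length}. Likewise the weight $y$
of a path of length at most $N$ satisfies $\rho(y)\le N$. So every
simple root is at least $4$ on $\mu^+$ and on $\lam^+-y$, and
Lemma~\ref{successor} applies. It gives, for $k\le N$, a bijection
between the paths of length $k$ ending at $u$ and the saturated chains
of length $k$ ending at $\lam$. A path of weight $y$ starting at $v$
corresponds to a chain starting at $v(\lam^+-y)$, which has chamber $v$.

Since $w\to ws_i$ is always an edge, $\ell(v,u)\le N$. Hence $\lam_v$
lies in $\Psi$ with codimension $\ell(v,u)$, and no element of $\Psi$
with chamber $v$ has smaller codimension. In particular
$\lam_v+v\gamma^\vee\notin\Psi$ for $\gamma\in\Phi^+$. Now
Proposition~\ref{vertex} gives (a). Part (b) follows from the bijection,
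because final segments of shortest paths are shortest.

As $\lam_v+v\gamma^\vee\notin\Psi$, a curve leading upward from $\lam_v$
must end at a successor $(\lam_v)^\gamma$. This element has chamber
$vs_\gamma$. By (a) and (b), it lies in $\Psi$ exactly when it equals
$\lam_{vs_\gamma}$. That equality says $\gamma\in D(v,u)$.
\end{proof}

\subsection{Arbitrary coweights}

For dominant $\nu$ the variety $X_{w_0\nu}$ is $\tP$-stable of dimension
$2\rho(\nu)$, and it is smooth at the points of $W\nu$. The set
$\Psi_{w_0\nu}$ consists of the weights of the irreducible
representation $V_\nu$ of the dual group. The following convolution is
familiar from the factorization of Schubert classes (see \cite{LM},
\cite{AR}).

\begin{proposition}\label{convolution}
Let $\lam$ have chamber $u$, let $\nu$ be dominant, and put
$\lam'=\lam+u\nu$. Then $\Psi_{\lam'}=\Psi_\lam+\Psi_{w_0\nu}$. Suppose
$\mu\in\Psi_{\lam'}$ has only one such decomposition $\eta+\zeta$. Then
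a neighborhood of $\mu$ in $X_{\lam'}$ is isomorphic to a neighborhood
of $(\eta,\zeta)$ in $X_\lam\times X_{w_0\nu}$.
\end{proposition}

\begin{proof}
Let
\[
Y=\{(g\tP,gy):\ g\tP\in X_\lam,\ y\in X_{w_0\nu}\}\subset\cL\times\cL.
\]
This is a Zariski locally trivial bundle over $X_\lam$ with fiber
$X_{w_0\nu}$. Its $T$-fixed points are the pairs $(\eta,\eta+\zeta)$
with $\eta\in\Psi_\lam$, $\zeta\in\Psi_{w_0\nu}$. Let $\phi$ be the
second projection. Its image is closed, irreducible and $\tB$-stable,
and contains $\lam'$. Since $\lam'$ has chamber $u$, \eqref{e:length}
gives $\ell(\lam')=\dim Y$. Hence $\phi(Y)=X_{\lam'}$.

The fiber over a fixed point is a projective $T$-variety with linearized
action. It has a fixed point, and has at least two unless it is a single
point. This proves the first assertion, and shows that the fiber over a
uniquely decomposable $\mu$ is one point.

Now $\lam'$ is a vertex by Proposition~\ref{vertex}, and a vertex of a
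Minkowski sum decomposes uniquely. So $\phi$ is bijective over
$e_{\lam'}$, hence birational. As $X_{\lam'}$ is normal, Zariski's main
theorem makes $\phi$ an isomorphism over a neighborhood of every point
with finite fiber.
\end{proof}

\begin{theorem}\label{vertices}
Let $\lam$ be any coweight, with chamber $u$.
\begin{enumerate}
\item[a)] $\lam_v\in\Psi_\lam\subset\lam_v-vQ_+^\vee$ for all $v\in W$.
The vertices of the moment polytope are exactly the $\lam_v$.
\item[b)] Up to smooth factors, the singularity of $X_\lam$ at $\lam_v$
depends only on $(v,u)$.
\item[c)] $X_\lam$ is rationally smooth at $\lam_v$ if and only if
$(v,u)$ is a rationally smooth pair.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose $\nu$ so that $\lam'=\lam+u\nu$ is deep. Then
$\lam'_v=\lam_v+v\nu$. For $\eta\in\Psi_\lam$ we have
$\eta+v\nu\in\Psi_{\lam'}$, so $\lam_v-\eta\in vQ_+^\vee$ by
Proposition~\ref{deep}. Also $v\nu-\zeta\in vQ_+^\vee$ for
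$\zeta\in\Psi_{w_0\nu}$. Thus a decomposition $\lam'_v=\eta+\zeta$ must
have $\eta=\lam_v$ and $\zeta=v\nu$. Since a decomposition exists,
$\lam_v\in\Psi_\lam$. Every vertex maximizes $(y,\cdot)$ for some $y$ in
an open Weyl chamber, and so is one of the $\lam_v$. This proves (a).

By Proposition~\ref{convolution}, $X_{\lam'}$ near $\lam'_v$ is the
product of $X_\lam$ near $\lam_v$ with a smooth variety. Any two
coweights with chamber $u$ admit a common $\lam'$, which proves (b). In
(c) we may therefore take $\lam$ deep, and apply the Carrell--Peterson
criterion with Proposition~\ref{deep}.
\end{proof}

Corollary~\ref{vertexcor} follows from part (a) and
Proposition~\ref{vertex}.

\section{Poincar\'e duality and local homology}\label{s:duality}

We use the equivariant multiplicities $\eqm_\eta$ of $X$ at its fixed
points (see \cite{Br}). They satisfy
\[
\int_X\tau=\sum_{\eta\in\Psi}\tau|_\eta\,\eqm_\eta
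\qquad\text{for all }\tau\in H^*_{\tT}(X).
\]
They are nonzero, since the fixed points are attractive. If
$|E(\mu)|=d=\dim X$, then the projection $\pi$ of $A_\mu$ is finite and
surjective, and $\eqm_\mu=\deg\pi/\prod_{a\in E(\mu)}a$.

\begin{lemma}\label{class}
Suppose $\tau\in H^{2d}_{\tT}(X;\bz)$ satisfies $\int_X\tau=1$, and
$\tau|_\eta=0$ for all $\eta\ne\mu$. Then $X$ is smooth at $\mu$.
\end{lemma}

\begin{proof}
We have $\tau|_\mu\eqm_\mu=1$. For $a\in E(\mu)$ the torus $\ker a$
fixes $C_a$ pointwise, and $\tau$ vanishes at the other end of $C_a$. So
$a$ divides $\tau|_\mu$. These roots are primitive and pairwise
non-proportional, so their product divides $\tau|_\mu$ over $\bz$. Hence
$|E(\mu)|\le d$, and equality holds by Lemma~\ref{finite}. Thus
$\tau|_\mu=k\prod a$ with $k\in\bz$, and $k\deg\pi=1$. A finite
birational map onto affine space is an isomorphism.
\end{proof}

\begin{proposition}\label{duality}
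If condition (b) of Theorem~\ref{smooth} holds, then $X$ is smooth at
$\mu$. If $X$ satisfies Poincar\'e duality over $\bz$, then $X$ is
smooth.
\end{proposition}

\begin{proof}
Assume (b). The fundamental class generates $H_{2d}(X,X-\{\mu\})$,
because it has multiplicity one at nearby smooth points. The local
cohomology vanishes in all other degrees, so the dual generator lifts to
$H^{2d}_{\tT}(X,X-\{\mu\})$. Its image in $H^{2d}_{\tT}(X)$ satisfies
the hypotheses of Lemma~\ref{class}.

Now assume Poincar\'e duality. The module $H^*_{\tT}(X;\bz)$ is free
over $H^*_{\tT}(pt;\bz)$ and reduces to $H^*(X;\bz)$. So the pairing
$\int_X\tau\sigma$ on it is perfect. Given $\mu$, choose $\tau$ with
$\int_X\tau\sigma=\sigma|_\mu$ for all $\sigma$. Then $\int_X\tau=1$,
and the localization theorem gives $\tau|_\eta\eqm_\eta=0$ for
$\eta\neq\mu$. Lemma~\ref{class} applies again.
\end{proof}

\section{Proof of the Smooth Locus Theorem~\ref{smooth}}\label{s:proof}

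It remains to decide which vertices are smooth. Note that a smooth slice
is equivariantly isomorphic to its tangent space. Its tangent weights
are then the weights of its invariant curves.

\begin{lemma}\label{step}
Let $\lam$ be deep with chamber $u$, and let $v\to w=vs_\gamma$ be the
first edge of a shortest path from $v$ to $u$. Suppose $X$ is smooth at
$\lam_w$. Then $X$ is smooth at $\lam_v$ if and only if
\begin{equation}\label{e:step}
D(v,u)-\{\gamma\}\equiv D(w,u)\pmod\gamma .
\end{equation}
In types $ADE$ it is equivalent to require that $|D(v,u)|=\ell(v,u)$.
\end{lemma}

\begin{proof}
Put $\mu=\lam_v$, $\eta=\lam_w$ and $Z=Z_\mu$. By
Proposition~\ref{deep}, $\eta$ covers $\mu$, and $\gamma$ lies in
$D(v,u)$ but not in $D(w,u)$. Since $Z_\eta$ is smooth,
$|D(w,u)|=\dim Z-1$.

Let $C$ be the invariant curve joining $\mu$ to $\eta$, and let $x$ be a
third point of $C$. Then $x\in Z$ and $C-\{\mu\}\subset e_\eta$. Let
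$S\subset T$ be the identity component of $\ker v\gamma$. It fixes $C$
pointwise, and $v\beta$ and $w\beta$ agree on $S$ for every root
$\beta$.

We first compute the weights of $S$ at $x$. The variety $X$ is smooth
along $e_\eta$. The $S$-weights of the normal bundle of $e_\eta$ are
constant on the connected set $C-\{\mu\}$, and at $\eta$ they are those
of $T_\eta Z_\eta$. The decomposition $A_\mu\cong e_\mu\times Z$ shows
that $Z$ is smooth at $x$, that $Z\cap e_\eta$ is a smooth curve equal
to $C$ near $x$, and that $T_xZ/T_xC\cong T_xX/T_xe_\eta$. Therefore
\begin{equation}\label{e:normal}
T_xZ/T_xC\ \text{ has $S$-weights }\ -v\beta|_S,\quad\beta\in D(w,u).
\end{equation}

Suppose $Z$ is smooth. The normal bundle of $C\cap Z$ in $Z$ has the
same $S$-weights at $x$ as at $\mu$. At $\mu$ they are $-v\beta|_S$ for
$\beta\in D(v,u)-\{\gamma\}$. This gives \eqref{e:step}, and
\eqref{e:step} implies $|D(v,u)|=\ell(v,u)$.

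Conversely, suppose $|D(v,u)|=\ell(v,u)$. The projection
$\pi=(f_\beta)_{\beta\in D(v,u)}$ of $Z$ is then finite and surjective.
By Lemma~\ref{finite}, $x$ is the only point of its fiber. So $\deg\pi$
is the local degree of $\pi$ at the smooth point $x$. The hypersurface
$Z'=\{f_\gamma=f_\gamma(x)\}$ is $S$-stable. It is smooth at $x$ and
transverse to $C$, since $f_\gamma$ is a coordinate on $C\cap Z$. The
other $f_\beta$ define an $S$-equivariant map
\[
\pi':Z'\longrightarrow\bigoplus_{\beta\in D(v,u)-\{\gamma\}}\bc_{-v\beta}
\]
whose only zero is $x$, again of local degree $\deg\pi$. The equivariant
Thom class of the origin thus pulls back to $\deg\pi$ times that of $x$.
Restricting to $x$ and using \eqref{e:normal}, we find
\begin{equation}\label{e:degree}
\prod_{\beta\in D(v,u)-\{\gamma\}}\beta\ \equiv\
\deg\pi\cdot\prod_{\beta\in D(w,u)}\beta\pmod\gamma .
\end{equation}
Both products are nonzero modulo $\gamma$. If \eqref{e:step} holds they
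are congruent, so $\deg\pi=1$. Then $\pi$ is an isomorphism and $Z$ is
smooth.

In types $ADE$, distinct positive roots $\beta,\gamma$ generate the root
lattice of a parabolic subsystem of type $A_2$ or $A_1\times A_1$. That
lattice is a direct summand of $Q$, so $\beta$ is primitive in
$Q/\bz\gamma$. By Gauss's lemma both products in \eqref{e:degree} are
primitive polynomials. Hence $\deg\pi=1$ with no further assumption.
\end{proof}

We can now prove Theorem~\ref{smooth}. Clearly (a) implies (b), and the
converse is Proposition~\ref{duality}. A smooth fixed point is some
$\lam_v$, by Proposition~\ref{vertex} and Theorem~\ref{vertices}(a). Fix
$v$ and any shortest path $v_0\to\cdots\to v_k$ from $v$ to $u$. We
claim that $X_\lam$ is smooth at $\lam_v$ if and only if \eqref{e:pair}
holds for this path.

By Theorem~\ref{vertices}(b) we may assume that $\lam$ is deep, so that
$\lam_{v_0}<\cdots<\lam_{v_k}=\lam$. The smooth locus is open and
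$\tB$-stable. If it contains $\lam_v$, it contains every $\lam_{v_i}$,
and Lemma~\ref{step} gives \eqref{e:pair}. The converse follows from the
same lemma by downward induction on $i$. This proves the theorem, and
shows that the choice of path is immaterial.

The last sentence of Lemma~\ref{step} gives the first assertion of
Corollary~\ref{ade} in the same way. The second then follows from
Theorem~\ref{vertices}(c) and Corollary~\ref{vertexcor}.

\section{Parabolic orbits}\label{s:orbits}

For a proper subset $I$ of the simple affine reflections
$s_0,\ldots,s_n$, let $P_I\supset\tB$ be the corresponding parabolic
subgroup and $W_I$ its Weyl group.

\subsection{The open orbit of the stabilizer}

We prove Corollary~\ref{conj}. Let $P_I$ be the stabilizer of $X_\lam$,
and suppose that the smooth locus is $P_I\lam$. Let $p\in\mathfrak t$ be
fixed by $W_I$. The fixed points of $P_I\lam$ form the orbit $W_I\lam$,
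so they are equidistant from $p$.

Each $(us_i,u)$ is a smooth pair. Indeed, for deep coweights the
corresponding cell has codimension one, and Schubert varieties are
normal. From the definition,
\[
\lam_{us_i}=\lam-k_i\,u\alpha_i^\vee,
\qquad k_i\in\{\alpha_i(\lam^+),\ \alpha_i(\lam^+)-1\}.
\]
By hypothesis $k_i\neq0$, so equidistance gives
$(u\alpha_i)(p)=\alpha_i(\lam^+)-k_i$ for all $i$. Thus $p$ is unique
and lies in $P^\vee$. It is therefore a vertex of the fundamental
alcove, equal to zero or a minuscule fundamental coweight, and
$P_I=z^{-p}\tP z^p$. Conversely, if $z^pX_\lam$ is $\tP$-stable, its
smooth locus is one $\tP$-orbit by Corollary~\ref{vertexcor}.

There are $|P^\vee/Q^\vee|$ such vertices $p$. The variety $X_\lam$ is
stable under $z^{-p}\tP z^p$ exactly when $a(\lam)\le0$ for the simple
affine roots $a$ vanishing at $p$. Their linear parts form a base of
$\Phi$, and different $p$ give different bases. Since
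$|\alpha(\lam)|\ge2$ for all roots, each $p$ accounts for one chamber.
\qed

\subsection{Closed orbits}

With Proposition~\ref{duality}, the next statement gives
\cite[Theorem 1.1]{BM}. We derive it from Corollary~\ref{vertexcor}.

\begin{proposition}[Billey--Mitchell]
If $\lam\in Q^\vee$ and $X_\lam$ is smooth, then $X_\lam=P_I\cdot0$ for
some $I$.
\end{proposition}

\begin{proof}
Assume $d=\dim X>0$. Every point of $\Psi$ is a vertex, so no string has
three points. Hence $a(\mu)=-1$ for all $\mu\in\Psi$ and $a\in E(\mu)$.
Let $\sigma_\mu$ be the sum of $E(\mu)$, which is the equivariant first
Chern class of $X$ at $\mu$. Since $H^2(X;\bq)$ is spanned by the
hyperplane class, $\sigma_\mu=\sigma_0-k\Lambda_\mu$ for a constant $k$.
Write $\sigma_0=(\kappa,\cdot)-d$. Evaluating $\sigma_\mu$ at $\mu$
gives
\[
2(\kappa,\mu)=k(\mu,\mu)\qquad(\mu\in\Psi).
\]
The vector $\kappa$ lies in the span of $\Psi$, and is nonzero because
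$0$ is a vertex. So $k\ne0$, and $\Psi$ lies on a sphere with center
$p=\kappa/k$.

Let $I$ be the set of letters in a reduced word for the shortest element
of the affine Weyl group taking $0$ to $\lam$. Each $s\in I$ exchanges
two points of $\Psi$, and so fixes $p$. Thus $I$ is proper, and
$X\subset Y_I=P_I\cdot0$.

Let $s_i\in I$ with $i\ne0$, and let $e,h,f$ be the corresponding
$\mathfrak{sl}_2$-triple. The subspace $M=T_0X$ of $T_0Y_I$ is stable
under $e$ and $h$, and $h$ has trace $(\kappa,\alpha_i^\vee)=0$ on it.
The injections $e^j:M_{-j}\to M_j$ between its $h$-eigenspaces are
therefore bijective. So $M$ is generated under $e$ by lowest weight
vectors, and is $f$-stable. Hence $M$ is stable under the Levi subgroup
of type $I-\{s_0\}$. That group acts irreducibly on $T_0Y_I$, because
$Y_I$ is a cominuscule flag variety \cite[\S4.1]{BM}. Thus $M=T_0Y_I$
and $X=Y_I$.
\end{proof}

\section{Proof of the Rational Smoothness Theorem~\ref{rational}}

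Write $\lam=\xi+u\nu$ as in \eqref{e:restricted}. For $\mu\in\Psi_\lam$
let $h_\lam(\mu)$ be the Euler characteristic of the local intersection
cohomology of $X_\lam$ at $\mu$. It is the value at $1$ of a
Kazhdan--Lusztig polynomial. It is a positive integer, and equals $1$
exactly when $X_\lam$ is rationally smooth at $\mu$ (\cite{Ku},
\cite{BrM}). By Lusztig \cite{Lu}, $h_{w_0\nu}(\zeta)$ is the
multiplicity of $\zeta$ in $V_\nu$.

We also use the geometric Steinberg formula (\cite{ABBGM}; see also
\cite{AR}, where the $\xi(u)$ correspond to the restricted elements).
Let $\phi:Y\to X_\lam$ be the convolution of $X_\xi$ with $X_{w_0\nu}$,
as in Proposition~\ref{convolution}. The formula says that $\phi_*$
takes the intersection complex of $Y$ to that of $X_\lam$.

\begin{proposition}\label{steinberg}
For any dominant $\nu$, $X_\lam$ is rationally smooth at $\mu$ if and
only if $\mu$ has a unique decomposition $\eta+\zeta$ with
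$\eta\in\Psi_\xi$ and $\zeta\in\Psi_{w_0\nu}$, the variety $X_\xi$ is
rationally smooth at $\eta$, and $\zeta$ has multiplicity one in
$V_\nu$.
\end{proposition}

\begin{proof}
The Euler characteristic of an equivariant complex on $\phi^{-1}(\mu)$
can be computed on the $T$-fixed points. Since $Y$ is locally a product,
this gives
$h_\lam(\mu)=\sum_{\eta+\zeta=\mu}h_\xi(\eta)\,h_{w_0\nu}(\zeta)$.
\end{proof}

Now let $\nu$ be strictly dominant, and suppose $X_\lam$ is rationally
smooth at $\mu=\eta+\zeta$. Choose $v$ so that $v^{-1}\zeta$ is
dominant, and write
\[
v^{-1}\zeta=\nu-\sum_{j\in J}c_j\alpha_j^\vee,\qquad c_j>0.
\]
Adding an element of $Q_+^\vee$ to a dominant weight cannot increase its
multiplicity. For adjacent nodes $i,j$ the weight
$\nu-\alpha_i^\vee-\alpha_j^\vee$ has multiplicity two. So the nodes of
$J$ are pairwise non-adjacent, and dominance gives
$2c_j\le\alpha_j(\nu)$.

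It follows that $\zeta\pm v\alpha_j^\vee$ are weights of $V_\nu$ for
$j\in J$. Any other positive root $\gamma$ involves a simple root
outside $J$. Then $\gamma(v^{-1}\zeta)>0$, and $\zeta-v\gamma^\vee$ is a
weight. By uniqueness of the decomposition, $\Psi_\xi$ contains no
$\eta+v\gamma^\vee$ with $\gamma\in\Phi^+$ and no $\eta-v\alpha_j^\vee$
with $j\in J$. So Lemma~\ref{cone} applies to $\eta$, both with $w=v$
and with $w=vs_j$. By Theorem~\ref{vertices},
$\eta=\xi_v=\xi_{vs_j}$ and $(v,u)$ is a rationally smooth pair. As
$\lam_v=\xi_v+v\nu$, the coweight $\mu$ has the stated form.

Conversely, let $\mu$ have that form. Then $\mu=\xi_v+\zeta$, where
$\zeta=v(\nu-\sum c_j\alpha_j^\vee)$ has multiplicity one and $X_\xi$ is
rationally smooth at $\xi_v$. In any decomposition $\mu=\eta'+\zeta'$,
both $\xi_v-\eta'$ and $v\nu-\zeta'$ lie in $vQ_+^\vee$. Hence
$\xi_v-\eta'=v\sum_{j\in J}b_j\alpha_j^\vee$ with $b_j\ge0$. This
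element equals $\xi_{vs_j}-\eta'$, which lies in $vs_jQ_+^\vee$, and so
$b_j=0$. The decomposition is thus unique, and
Proposition~\ref{steinberg} completes the proof. \qed

\section{The twisted affine Grassmannians}

Let $\sigma$ be a diagram automorphism of order $r>1$ of a
simply-connected simple complex group $H$. Let it act on loops as well,
with $z\mapsto e^{2\pi i/r}z$. The twisted affine Grassmannian
\[
H(\bc[z,z^{-1}])^\sigma/H(\bc[z])^\sigma
\]
is a Kac--Moody flag variety \cite{PR}. In the language of \cite{HR} it
belongs to an absolutely special vertex. Its Weyl group is the affine
Weyl group of the following root system $\Phi$, where the roots of $C_1$
count as long:
\[
\begin{array}{c|ccccc}
(H,r)&(A_{2n-1},2)&(A_{2n},2)&(D_{n+1},2)&(E_6,2)&(D_4,3)\\ \hline
\Phi&B_n&C_n&C_n&F_4&G_2
\end{array}
\]
The cells are indexed by $Q^\vee$, with the same length function and
order as before. The real roots are the multiples $m_aa$ of the
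functions $a=\alpha+k$ (see \cite[Chapters 6, 8]{Kac}). Here $m_a=r$ if
$\alpha$ is short, or if $H$ has type $A_{2n}$ and $k$ is odd. Otherwise
$m_a=1$.

For $\alpha\in\Phi$ put $m(\alpha)=r$ if $\alpha$ is short, or if $H$
has type $A_{2n}$ and $\alpha<0$. Otherwise put $m(\alpha)=1$.

\begin{theorem}\label{twisted}
Theorem~\ref{smooth} and Corollary~\ref{vertexcor} hold in the twisted
affine Grassmannian, provided that in \eqref{e:pair} each root $\beta$
of a set $D(w,u)$ is replaced by $m(w\beta)\beta$.
\end{theorem}

\begin{proof}
Let $\tT$ be the torus whose character group is the affine root lattice,
and let $T$ be the identity component of the kernel of the imaginary
roots. Real roots are primitive, being conjugate to simple roots. The
facts of Section~\ref{s:notation} hold with $m_aa$ in place of $a$ as
the weight of $U_a$ and $C_a$. Sections~\ref{s:polytope}--\ref{s:proof}
use only those facts, and the coweight $\nu$ in Theorem~\ref{vertices}
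can be taken in $Q^\vee$. The factors $m_a$ enter at two places.

The first is the bracket in Proposition~\ref{vertex}. For the functions
$a,b$ of \eqref{e:ab} we have $m_a=m_b$, unless $H$ has type $A_{2n}$
and $\alpha$ is long. In that case $\alpha(\mu)$ is even, so $m_a=2$ and
$m_b=1$. Thus $j=m_a/m_b$ is always an integer. The vector $x_a$ has
weight $-2j$ for the copy of $\mathfrak{sl}_2$ belonging to $b$. Hence
$(\operatorname{ad}x_b)^jx_a$ is a nonzero tangent vector, of imaginary
weight $-m_a$.

The second is Proposition~\ref{deep}(c). The curve indexed by $\gamma$
is $C_a$, where $a=-v\gamma$ if $v\gamma>0$ and $a=-v\gamma-1$
otherwise. Its $T$-weight is now $-m(v\gamma)v\gamma$. With these
weights in \eqref{e:normal} and \eqref{e:degree}, the proof of
Lemma~\ref{step} gives the rescaled congruence.
\end{proof}

For anti-dominant $\lam$ this is the result of \cite{BH2} and \cite{PZ}
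over $\bc$.

\section{Examples in rank two}

By Theorem~\ref{vertices}, the smooth pairs $(v,u)$ can also be read off
from the single variety $X_{\xi(u)}$.

\medskip

$A_2$: Each $X_{\xi(u)}$ is a point or a line, so all pairs are smooth.
The smooth fixed points of any $X_\lam$ are exactly the vertices of its
moment polygon. The conjecture of \cite{BM} already fails for the
threefold with $\lam=-\alpha_2^\vee$. Its stabilizer is $P_{\{s_2\}}$,
whose open orbit has fixed points $\pm\alpha_2^\vee$. But the vertices
$\alpha_1^\vee$ and $\alpha_1^\vee+\alpha_2^\vee$ are smooth as well.

\medskip

$C_2$: Let $\alpha_1$ be short. The varieties $X_{\xi(u)}$ are a point,
a line, a quadric cone of dimension two, and the cone over the Veronese
surface, each occurring twice. The singular point of the last is not a
vertex of its polygon. The two quadric cones give the only pairs that
are not smooth:
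\[
(1,\,s_1s_2s_1),\quad(s_1,\,s_1s_2s_1),\quad
(w_0,\,s_1s_2),\quad(s_2s_1s_2,\,s_1s_2).
\]
To see \eqref{e:pair} fail, take $u=s_1s_2$ and the path
$w_0\to s_1s_2s_1\to u$, for which $\gamma_1=\alpha_2$. Here
$D(w_0,u)=\{\alpha_2,\,2\alpha_1+\alpha_2\}$ and
$D(s_1s_2s_1,u)=\{\alpha_1\}$, and
$2\alpha_1+\alpha_2\not\equiv\alpha_1\pmod{\alpha_2}$. In the twisted
Grassmannian of $(D_3,2)$ the short root $\alpha_1$ is doubled, and the
same pair is smooth.

\end{document}
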